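# Lattice packings of convex bodies are not always optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct a centrally symmetric convex polytope whose translates can be packed more densely than in any of its lattice packings. In the plane this is impossible, by a theorem of Rogers and L. Fejes Tóth. We also deduce that the lattice packing density of a cylinder over a three-dimensional convex body can exceed that of its base.

## 1. Introduction

For a convex body $K\subset\mathbb R^d$, let $\delta_T(K)$ be the greatest density of a packing by translates of $K$, and $\delta_L(K)$ the greatest density of a lattice packing. Is it always true that $\delta_T(K)=\delta_L(K)$?

Stein [13] already called this question classical in 1972. It is Problem 1 in Zong's survey [17]. Bezdek and Kuperberg [1, §4] single out the three-dimensional case as the main question on translative packing in space.

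**Previous results.** Equality holds in the following cases:

- every planar convex body (L. Fejes Tóth [6], Rogers [12]);
- convex bodies that tile by translations (Venkov, McMullen; see [10]);
- balls in dimensions $3$, $8$ and $24$ [9, 14, 5].

Equality can fail for non-convex sets, as shown by von Wolff [15], Stein [13], and Bezdek and Kertész (see [1]). Some non-lattice ball packings, such as Best's in dimension $10$, beat the best *known* lattices [4], but no matching upper bound for lattices is available. To my knowledge, no convex body with $\delta_T>\delta_L$ has been exhibited in any dimension.

**Theorem 1.** Let $d\ge3$. For every sufficiently small $\varepsilon>0$, the centrally symmetric convex polytope $K_\varepsilon\subset\mathbb R^d$ defined in Section 3 satisfies
$$\frac{\delta_T(K_\varepsilon)}{\delta_L(K_\varepsilon)}\ \ge\ 1+(d-2)\varepsilon^6-O(\varepsilon^7)\ >\ 1 .$$
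This bound is achieved by a packing whose centres form two cosets of a lattice.

Thus $\delta_T=\delta_L$ holds for all convex bodies in $\mathbb R^d$ if and only if $d\le2$.

In $\mathbb R^3$ the example is a perturbed truncated octahedron. With $\kappa=16\varepsilon/(1+4\varepsilon)$, the body $2K_\varepsilon$ is given by
$$|x|+2|y|\le3,\qquad |z|\le2,\qquad 4|y|+|z|\le5-4\varepsilon,$$
$$2|x|\pm z+\bigl|\kappa y+\varepsilon^2(z\mp1)\bigr|\le3+\kappa\varepsilon .$$
One step of the proof uses compactness, so we do not obtain a numerical threshold for $\varepsilon$.

**Corollary 2.** Let $d\ge3$.

1. The convex bodies in $\mathbb R^d$ with $\delta_T>\delta_L$ form a nonempty open set in the Hausdorff metric. It contains smooth, strictly convex, centrally symmetric bodies.
2. There is a centrally symmetric convex polytope $K\subset\mathbb R^d$ with $\delta_L(K\times[0,1])>\delta_L(K)$.

Part 2 concerns a question of Cassels [2, pp. 227–228]: is $\delta_L$ multiplicative under Cartesian products? Gargava [7] recently gave a counterexample in dimension $4+4$. Ours starts in dimension $3+1$. This total dimension is the least possible, since cylinders over planar convex bodies satisfy equality (Chalk and Rogers [3], Yeh [16]).

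**Method.** We adapt the idea with which Gerencsér and Harangi [8] constructed large acute sets. They start from an extremal configuration with many equalities. They couple a small transverse displacement with a second displacement of the order of its square. They then continue on much smaller scales, so that the inequalities already gained survive.

Our extremal configuration is a tiling, and we perturb it on three scales.

1. We shave some facets and put ridges of height about $\varepsilon^2$ on others. A neighbouring body clears a ridge by moving sideways by $\pm\varepsilon$. This produces two optimal lattices built from the same layers. Alternating the two layer shifts gives a zigzag packing of equal density, as in hexagonal close packing.
2. We change the slopes of the ridges, which are of order $\varepsilon$, by $\varepsilon^2$. Both lattices remain optimal, but the zigzag is no longer in equilibrium.
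3. We move the zigzag by about $\varepsilon^3$ and gain density of order $\varepsilon^6$.

**Conventions.** Implied constants depend only on $d$. We write $\|\cdot\|$ for the standard Euclidean norm of a vector or matrix. If $K=-K$, then $K+X$ is a packing exactly when no difference of distinct points of $X$ lies in $\operatorname{int}(2K)$.

## 2. A rigid tiling

Put $N=4(d-2)$ and $J=\{1,\dots,d\}\setminus\{1,3\}$. Define weights and an inner product by
$$p_1=2,\qquad p_3=1,\qquad p_j=N\ \ (j\in J),\qquad \langle x,y\rangle=\sum_i p_ix_iy_i .$$
Angles in this section refer to this inner product. Volume always means standard Lebesgue measure. Let
$$\Gamma=\Bigl\{v\in\mathbb Z^d:\sum_i v_i\text{ is even}\Bigr\},\qquad R=\{\pm e_i\pm e_j:i\ne j\}\cup\{\pm2e_3\}.$$
Then $\det\Gamma=2$. Define
$$D_0=\{x:\langle x,v\rangle\le\langle v,v\rangle\text{ for all }v\in R\},\qquad P=\tfrac12D_0 .$$
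Explicitly, $D_0$ is given by
$$|x_3|\le2,\qquad p_i(|x_i|-1)+p_j(|x_j|-1)\le0\quad(i\ne j).$$
Direct inspection gives
$$\langle v',v\rangle<\langle v,v\rangle\qquad\text{for distinct }v,v'\in R.\tag{1}$$
So each $v\in R$ defines a facet $F_v$ of $P$ with outer normal $v$.

On $D_0$ we have $|x_i|\le1+1/p_i<2$ for $i\neq3$. If $|x_3|=2$, then $|x_i|\le1-1/p_i$. Hence
$$\Gamma\cap D_0=\{0\}\cup R\cup R',\tag{2}$$
where $R'$ consists of the vectors of $\Gamma\cap\{0,\pm1\}^d$ with at least four nonzero coordinates.

**Lemma 3.** $P$ is the Voronoi cell of $\Gamma$. Moreover, $\Gamma$ is the only lattice $\Lambda$ for which $P+\Lambda$ is a tiling.

*Proof.* Every $v\in\Gamma$ is a sum of vectors $r_k$ of the form $\pm e_i\pm e_j$ or $\pm2e_i$ whose nonzero coordinates have the same signs as those of $v$. These vectors have pairwise nonnegative inner products. For $x\in D_0$ we get
$$\langle x,v\rangle\le\sum_k\langle r_k,r_k\rangle\le\langle v,v\rangle .$$
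Thus $P$ is the Voronoi cell. In particular, $\operatorname{vol}P=2$ and $F_v=P\cap(P+v)=F_{-v}+v$.

If $x\in F_v\cap F_{v'}$, then
$$\langle v,v\rangle+\langle v',v'\rangle=2\langle x,v+v'\rangle\le\langle v+v',v+v'\rangle,$$
so $\langle v,v'\rangle\ge0$. All dihedral angles of $P$ are therefore at least $\pi/2$. Call a $(d-2)$-face $F_v\cap F_{v'}$ *obtuse* if $\langle v,v'\rangle>0$. Every tiling $P+\Lambda$ has the following property.

> $(*)$ An obtuse face of one tile cannot meet the relative interior of a facet of another tile in a set of dimension $d-2$.

Otherwise, choose a point of that intersection lying on no face of dimension at most $d-3$ of any tile. Take a small ball about it. The first tile occupies a fraction of the ball strictly between $1/4$ and $1/2$, and the second occupies exactly $1/2$. The remaining fraction is strictly between $0$ and $1/4$. But every tile containing the point occupies at least $1/4$. This proves $(*)$.

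The facet $T=F_{2e_3}$ is the box
$$x_3=1,\qquad |x_i|\le\tfrac12(1-1/p_i)\quad(i\ne3).$$
The only other facets meeting it are the $F_{e_3\pm e_i}$. Fix $v=e_3\pm e_i$ with $i\neq3$, and let $G=T\cap F_v$. This is an obtuse face, and it is the subset of $F_v$ on which $x_3$ is largest.

The other tiles that meet $F_v$ in dimension $d-1$ cover $F_v$. So one of them meets $G$ in dimension $d-2$. Write this tile as $P+v+t$. It meets $F_v$ along its facet $F_{-v}+v+t=F_v+t$, and $\langle t,v\rangle=0$.

By $(*)$, the set $G\cap(F_v+t)$ lies in the relative boundary of $F_v+t$. Thus the affine hull of $G$ supports $F_v+t$ within the hyperplane of $F_v$. Since $F_v+t$ overlaps $F_v$, both lie on the side $x_3\le1$. It follows that $t_3=0$, and that $G$ and $G+t$ overlap in dimension $d-2$.

Suppose $t\ne0$. Then the relative interior of $G+t$ contains a point $x$ in the relative interior of a facet of the box $G$. That facet is $G\cap F_{v'}$ for some $v'=e_3\pm e_j$ with $j\notin\{i,3\}$. Exactly three facets of $P$ contain $x$, namely $T$, $F_v$ and $F_{v'}$. So $F_v\cap F_{v'}$ is a $(d-2)$-face, and it is obtuse because $\langle v,v'\rangle=1$. Its points near $x$ with $x_3<1$ lie in the relative interior of $F_v+t$. This contradicts $(*)$.

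Hence $t=0$ and $v\in\Lambda$. The vectors $e_3\pm e_i$ generate $\Gamma$, and $\det\Lambda=\operatorname{vol}P=\det\Gamma$. Therefore $\Lambda=\Gamma$. ∎

## 3. The polytope

Let $\kappa=4N\varepsilon/(1+4\varepsilon)$. We will use this definition in the forms
$$\kappa\left(\tfrac14+\varepsilon\right)=N\varepsilon,\qquad \kappa=4\varepsilon(N-\kappa).\tag{3}$$
Let $D_\varepsilon$ be the set of $x\in\mathbb R^d$ such that both $x$ and $-x$ satisfy the following conditions.

- **(a)** $p_i(|x_i|-1)+p_j(|x_j|-1)\le0$ for distinct $i,j\ne3$.
- **(b)** $x_3\le2$.
- **(c)** $N(|x_2|-1)+(x_3-1)\le-N\varepsilon$.
- **(d)** $p_i(|x_i|-1)+(x_3-1)+|\kappa x_2+\varepsilon^2(x_3-1)|\le\kappa\varepsilon$ for $i\notin\{2,3\}$.
- **(e)** $\sum_{i\in S}p_i(|x_i|-1)\le-2N\varepsilon$ for every set $S$ of four indices.

Condition (e) is vacuous for $d=3$. Put $K_\varepsilon=\frac12D_\varepsilon$.

At $\varepsilon=0$ these conditions define $D_0$, with (e) redundant. They amount to finitely many linear inequalities whose coefficients change by $O(\varepsilon)$. So $D_\varepsilon$ is a centrally symmetric convex polytope with
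$$(1-O(\varepsilon))D_0\subset D_\varepsilon\subset(1+O(\varepsilon))D_0.\tag{4}$$

Up to sign, the vectors of $R$ correspond to conditions as follows.

| Vector | Condition |
|---|---|
| $e_i\pm e_j$ with $i,j\ne3$ | (a) for $i,j$ |
| $2e_3$ | (b) |
| $e_3\pm e_2$ | (c) |
| $e_3\pm e_i$ with $i\notin\{2,3\}$ | (d) for $i$ |

At $\varepsilon=0$, each of these vectors satisfies all the other conditions strictly. This follows from (1) and, for (e), by inspection. Consequently, for small $\varepsilon$:

> $(**)$ A point in a fixed small neighbourhood of a listed vector lies outside $\operatorname{int}D_\varepsilon$ if and only if it satisfies the corresponding condition with $\le$ replaced by $\ge$.

## 4. A periodic packing

**Proposition 4.** For small $\varepsilon$ there is a packing $K_\varepsilon+X$ in which $X$ is a union of two cosets of a lattice and the volume per point of $X$ is
$$2\bigl(1-(d-2)\varepsilon^6+O(\varepsilon^7)\bigr).$$

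*Proof.* Set
$$u=\tfrac12\varepsilon^3,\qquad \beta=2\varepsilon^6,\qquad \xi_1=-\tfrac12N\beta,\qquad \xi_j=\beta\quad(j\in J).$$
Thus $p_1\xi_1=-N\beta$ and $p_j\xi_j=N\beta$ for $j\in J$. By (3),
$$\kappa\beta+\varepsilon^2\kappa u=N\beta.\tag{5}$$
Define a linear map $B$ and a vector $w$ by
$$Be_i=(1+\xi_i)e_i\quad(i\ne2,3),\qquad Be_2=(1+\beta)e_2+(N+\kappa)u\,e_3,\qquad Be_3=e_3-u\,e_2,$$
$$w=(\varepsilon+\beta)e_2+\kappa u\,e_3 .$$
Let
$$X=\{Bv:v\in\Gamma,\ v_3\text{ even}\}\ \cup\ \{Bv+w:v\in\Gamma,\ v_3\text{ odd}\}.$$

The difference of two points of $X$ with distinct labels has the form $x=Bv$ with $v_3$ even, or $x=Bv+\sigma w$ with $v_3$ odd. Here $0\ne v\in\Gamma$ and $\sigma=\pm1$. We show that $x\notin\operatorname{int}D_\varepsilon$. By (2) and central symmetry, the following cases suffice.

**$v\notin D_0$.** By discreteness, $v\notin(1+c)D_0$ for a constant $c>0$. Since $x=v+O(\varepsilon\|v\|)$, the claim follows from (4).

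**$v\in R'$.** Here $x$ is within $O(\varepsilon^3)$ of $v$ or of $v\pm\varepsilon e_2$. Choose $S$ inside the support of $v$. The left side of (e) is at least $-N\varepsilon-O(\varepsilon^3)>-2N\varepsilon$.

**$v=e_i\pm e_j$ with $i,j\ne3$.** The left side of (a) is $p_i\xi_i+p_j\xi_j\ge0$.

**$v=2e_3$.** Here $x_3=2$.

**$v=e_3+\tau e_2$ with $\tau=\pm1$.** We have
$$|x_2|-1=\beta+\tau\sigma(\varepsilon+\beta)-\tau u,\qquad x_3-1=\tau(N+\kappa)u+\sigma\kappa u .$$
The left side of (c) equals
$$-N\varepsilon+(1+\tau\sigma)\bigl(N(\varepsilon+\beta)+\sigma\kappa u\bigr)\ge-N\varepsilon .$$

**$v=e_3\pm e_i$ with $i\notin\{2,3\}$.** We have
$$|x_i|-1=\xi_i,\qquad x_2=\sigma(\varepsilon+\beta)-u,\qquad x_3-1=\sigma\kappa u .$$
The expression $\kappa x_2+\varepsilon^2(x_3-1)$ has sign $\sigma$. By (5), the left side of (d) equals
$$p_i\xi_i+\sigma\kappa u+\kappa(\varepsilon+\beta)-\sigma\kappa u+\varepsilon^2\kappa u=\kappa\varepsilon+p_i\xi_i+N\beta\ge\kappa\varepsilon .$$

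So $K_\varepsilon+X$ is a packing. Its volume per point is $2\det B$, and
$$\det B=\left(1-\tfrac12N\beta\right)(1+\beta)^{d-3}\bigl(1+\beta+(N+\kappa)u^2\bigr).$$
Since $N=4(d-2)$, this equals
$$1-(d-2)\beta+Nu^2+O(\varepsilon^7)=1-(d-2)\varepsilon^6+O(\varepsilon^7).\qquad ∎$$

## 5. The bound for lattices

Let $E_{23}$ be the matrix unit sending $e_3$ to $e_2$. The two optimal lattices mentioned in the introduction are $M_\sigma\Gamma$, where
$$M_\sigma=\mathrm{Id}+\sigma\varepsilon E_{23},\qquad\sigma=\pm1 .$$
Both have determinant $2$. Because the gain in Proposition 4 is so small, we need a lower bound for lattices with no error term. As in Voronoi's criterion for extreme forms, we express the linear part of the determinant through the slacks in the contact conditions. We then control the quadratic part.

**Lemma 5.** There is $\eta=\eta(d)>0$ with the following property. If $0<\varepsilon<\eta$, $\|M-\mathrm{Id}\|<\eta$, and $Mv\notin\operatorname{int}D_\varepsilon$ for all $v\in R$, then $\det M\ge1$.

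*Proof.* Write $A=M-\mathrm{Id}=(a_{ij})$, and put
$$h_{ij}=p_ia_{ij}+p_ja_{ji},\qquad U=\kappa a_{23}+\varepsilon^2a_{33},\qquad V_i=\kappa a_{2i}+\varepsilon^2a_{3i}.$$
Applying $(**)$ to the points $Mv$ gives
$$|h_{ij}|\le p_ia_{ii}+p_ja_{jj}\qquad(i\ne j,\ \ i,j\ne3),\tag{6a}$$
$$a_{33}\ge0,\tag{6b}$$
$$|h_{23}|\le Na_{22}+a_{33}+N\varepsilon,\tag{6c}$$
$$p_ia_{ii}+a_{33}+\tau h_{i3}+|U+\tau V_i|\ge\kappa\varepsilon\qquad(i\ne2,3,\ \ \tau=\pm1).\tag{6d}$$

**Slacks.** Let $m=\max(|U|,|V_1|)-\kappa\varepsilon$, and define
$$s_1=2a_{11}+a_{33}+m,\qquad s_3=a_{33},\qquad s_j=2a_{11}+Na_{jj}\quad(j\in J).$$
All of these are nonnegative. For $s_1$, average (6d) over $\tau$ with $i=1$. For the others, use (6a) and (6b). Let $s=\sum_is_i$. Since $|J|=N/4$ and $N\ge4$,
$$\operatorname{tr}A=\frac1N\sum_{j\in J}s_j+\frac{s_1+3s_3-m}{4}\ \ge\ \frac sN-\frac m4.\tag{7}$$

We distinguish two cases, and in each we define a matrix $C=(c_{ij})$ and a number $r$.

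- **Case I: $|U|\ge|V_1|$.** Choose $\sigma=\pm1$ with $\sigma U=|U|$. Put $C=M-M_\sigma$ and $r=\|C\|$.
- **Case II: $|U|<|V_1|$.** Put $C=A$ and $r=\|A\|+\varepsilon$.

In both cases $C$ agrees with $A$ outside the entry $(2,3)$. In Case I,
$$m=\sigma\kappa c_{23}+\sigma\varepsilon^2s_3.\tag{8}$$
Put
$$\rho=(\varepsilon+r)(s+r^2).$$
We will prove that, for some $c_0=c_0(d)>0$,
$$\det M-1\ge c_0(s+r^2)-O(\rho).\tag{9}$$
Since $\varepsilon+r\le3\eta$, this proves the lemma for small $\eta$.

**Estimates common to both cases.** We have
$$m=O(\varepsilon r),\qquad |U+\tau V_i|\le\kappa\varepsilon+O(\varepsilon r),\qquad s=O(r).$$
In Case I these follow from (8), and in Case II from $\varepsilon\le r$. The definitions of the $s_i$, followed by (6a), (6d) and (6c), now give
$$\begin{aligned}
a_{ii}&=O(s+\varepsilon r),\\
h_{ij}&=O(s+\varepsilon r)\qquad(i\ne j,\ \{i,j\}\ne\{2,3\}),\\
|h_{23}|&\le N\varepsilon+O(s+\varepsilon r).
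\end{aligned}\tag{10}$$

The product of an $O(r)$ quantity and an $O(s+\varepsilon r)$ quantity is $O(\rho)$. In particular, $a_{ii}a_{jj}=O(\rho)$ for all $i,j$, including $i=j$. For distinct $i,j$ with $\{i,j\}\ne\{2,3\}$,
$$-a_{ij}a_{ji}=\frac{p_i^2a_{ij}^2+p_j^2a_{ji}^2-h_{ij}^2}{2p_ip_j}\ \ge\ \frac{a_{ij}^2+a_{ji}^2}{2N}-O(\rho).\tag{11}$$
We also use the expansion
$$\det(\mathrm{Id}+Y)=1+\operatorname{tr}Y+\sum_{i<j}(y_{ii}y_{jj}-y_{ij}y_{ji})+O(\|Y\|^3).\tag{12}$$

**Case I.** Apply (12) to $Y=M_\sigma^{-1}C=C-\sigma\varepsilon E_{23}C$. Since $\det M_\sigma=1$,
$$\det M-1=\operatorname{tr}A-\sigma\varepsilon a_{32}-\sum_{i<j}c_{ij}c_{ji}+O(\rho).\tag{13}$$
Put
$$b=Na_{22}+a_{33},\qquad g=Nc_{23}+a_{32}=h_{23}-\sigma N\varepsilon,\qquad \lambda=b-\sigma g.$$
All three are $O(r)$, and $b=O(s+\varepsilon r)$. By (6c), $0\le\lambda\le2N\varepsilon+2b$. Therefore
$$g^2=(\lambda-b)^2=\lambda^2+O(\rho)\le2N\varepsilon\lambda+O(\rho).\tag{14}$$

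Next, $b=s_2-s_1+2s_3+m=m+O(s)$ and $\sigma a_{32}=b-\lambda-\sigma Nc_{23}$. With (7), this gives
$$\operatorname{tr}A-\sigma\varepsilon a_{32}\ \ge\ \frac sN+\varepsilon\lambda-\left(\tfrac14+\varepsilon\right)m+\sigma N\varepsilon c_{23}-O(\varepsilon s).$$
Substitute (8). The terms in $c_{23}$ cancel exactly, by (3). Using (14), we obtain
$$\operatorname{tr}A-\sigma\varepsilon a_{32}\ \ge\ \frac sN+\frac{g^2}{2N}-O(\rho).$$
Finally,
$$\frac{g^2}{2N}-c_{23}a_{32}=\frac{N^2c_{23}^2+a_{32}^2}{2N}.$$
Insert the last two displays and (11) into (13). Since the squared diagonal entries of $C$ are $O(\rho)$, we get
$$\det M-1\ge\frac sN+\frac{r^2}{2N}-O(\rho),$$
which proves (9).

**Case II.** Put $q=|a_{21}|$ and $t=|a_{23}|$. Since $\kappa=4N\varepsilon+O(\varepsilon^2)$ and $\varepsilon\le r$,
$$m=|V_1|-\kappa\varepsilon=4N\varepsilon(q-\varepsilon)+O(\rho).$$
Recall that $h_{12}=2a_{12}+Na_{21}$ and $h_{23}=Na_{23}+a_{32}$. By (10),
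$$-a_{12}a_{21}=\tfrac N2q^2+O(\rho),\qquad -a_{23}a_{32}\ge Nt^2-N\varepsilon t-O(\rho).$$
Together with (7), these give
$$\operatorname{tr}A-a_{12}a_{21}-a_{23}a_{32}\ \ge\ \frac sN+N\left[\tfrac12(q-\varepsilon)^2+\left(t-\tfrac\varepsilon2\right)^2+\tfrac14\varepsilon^2\right]-O(\rho).$$
The bracket is a positive definite quadratic form in $(\varepsilon,q,t)$. Also, by (10),
$$a_{12}^2+a_{32}^2=O(\varepsilon^2+q^2+t^2+\rho).$$
All remaining off-diagonal entries are controlled by (11), and the squared diagonal entries are $O(\rho)$. Thus (12), applied to $Y=A$, gives (9). ∎

To pass from lattices near $\Gamma$ to all lattices, we use Mahler's compactness theorem ([11]; see [2, Chapter V]). It says the following. Suppose a sequence of lattices in $\mathbb R^d$ has bounded determinants, and a fixed ball about $0$ contains no nonzero point of any of them. Then some subsequence has the form $L_k\Lambda$, where $\Lambda$ is a lattice and the matrices $L_k$ tend to $\mathrm{Id}$.

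**Proposition 6.** For all sufficiently small $\varepsilon>0$, every packing lattice of $K_\varepsilon$ has determinant at least $2$.

*Proof.* Otherwise there are $\varepsilon_k\to0$ and packing lattices $\Lambda_k$ of $K_{\varepsilon_k}$ with $\det\Lambda_k<2$. By (4) and Mahler's theorem, we may assume that $\Lambda_k=L_k\Lambda$ with $L_k\to\mathrm{Id}$.

Then $\det\Lambda\le2$. By (4), $\Lambda$ has no nonzero point in $\operatorname{int}D_0$. So $P+\Lambda$ is a lattice packing of density at least $1$, and hence a tiling. Lemma 3 gives $\Lambda=\Gamma$.

For large $k$, Lemma 5 now gives $\det L_k\ge1$. Thus $\det\Lambda_k\ge2$, a contradiction. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Propositions 6 and 4 give, respectively,
$$\delta_L(K_\varepsilon)\le\frac{\operatorname{vol}K_\varepsilon}{2},\qquad \delta_T(K_\varepsilon)\ge\frac{\operatorname{vol}K_\varepsilon}{2\bigl(1-(d-2)\varepsilon^6+O(\varepsilon^7)\bigr)} .$$
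Dividing proves the theorem. ∎

*Proof of Corollary 2.* If $\alpha^{-1}K\subset K'\subset\alpha K$ with $\alpha\ge1$, then passing from $K$ to $K'$ changes each of $\delta_T$ and $\delta_L$ by a factor of at most $\alpha^{2d}$. Both densities are therefore continuous. Smooth, strictly convex, centrally symmetric bodies are dense among the centrally symmetric convex bodies. This proves part 1.

For part 2, take $K=K_\varepsilon$ and write the set of Proposition 4 as $X=L\cup(L+z)$, where $L$ is a lattice. Let $\widetilde L\subset\mathbb R^{d+1}$ be the lattice generated by $L\times\{0\}$ and $(z,\frac12)$.

Consider a nonzero vector of $\widetilde L$ whose last coordinate has absolute value less than $1$. Its first $d$ coordinates form a difference of two distinct points of $X$, so they give a point outside $\operatorname{int}(2K)$. Hence $\widetilde L$ is a packing lattice for $K\times[0,1]$.

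Its determinant is $\frac12\det L$. The density of this lattice packing therefore equals that of $K+X$, which exceeds $\delta_L(K)$. ∎
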